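\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Dv}{\Delta_{\mathrm v}}
\newcommand{\Dh}{\Delta_{\mathrm h}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title{\textbf{Uniqueness and non-uniqueness of supersymmetric AdS$_5$ black holes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study supersymmetric solutions of five-dimensional minimal gauged supergravity containing a smooth, locally spherical horizon. For almost every value of the two parameters of the horizon, we prove that the solution is locally the black hole of Chong, Cveti\v c, L\"u and Pope or its near-horizon geometry. We assume no rotational symmetry, no analyticity and no asymptotic condition. For these parameters, black lenses, multi-black holes and exterior two-cycles are thereby excluded. We also show that some parameters must be left out: for a dense set of Gutowski--Reall horizons we construct, near the horizon, analytic toric solutions that do not belong to the known family.
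\end{abstract}

\noindent{\small\textbf{2020 Mathematics Subject Classification:} 83C57, 83E50, 53C25, 53C55, 35B60.\\
\textbf{Keywords:} gauged supergravity; black hole uniqueness; K\"ahler cones; unique continuation.}

\tableofcontents

\section{Introduction}

Supersymmetric black holes in five-dimensional anti-de Sitter space play a central role in holography, where their entropy is compared with a count of states in the dual field theory. The comparison calls for a classification of these black holes (see \cite{LO,LNO1} and the references therein). Without a cosmological constant there are many of them, including black lenses, multi-black holes and black holes with two-cycles in the exterior. In minimal gauged supergravity, by contrast, the known asymptotically AdS$_5$ examples with a smooth horizon are those of Chong, Cveti\v c, L\"u and Pope (CCLP) \cite{CCLP}. They are parametrized by the convex set
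\[
\mathcal P=\{(a,b)\in\R^2 \mid |a|<1,\ |b|<1,\ a+b+ab>0\},
\]
and the diagonal $a=b$ is the earlier family of Gutowski and Reall \cite{GR}. Whether there are others is a long-standing question.

Gauntlett and Gutowski showed in \cite{GG} that the geometry transverse to the supersymmetric Killing field is K\"ahler wherever this field is timelike. Cassani and Martelli \cite{CM} then found that the only constraint on the K\"ahler metric is
\begin{equation}\label{eq:CM}
\nabla^2\Big(\tfrac12\nabla^2R+\tfrac23|\Ric|^2-\tfrac13R^2\Big)+\nabla^a(R_{ab}\nabla^bR)=0,
\end{equation}
where $R$ is the scalar curvature. This is an equation of order eight for the potential, and a horizon is a conical singularity of the metric.

The possible near-horizon geometries are known \cite{KLR,GGPS,GGS}. In particular, a horizon whose cross-section has finite fundamental group has the near-horizon geometry of a CCLP black hole, and so it has \emph{parameters} $(a,b)\in\mathcal P$. Away from the horizon, uniqueness has been proved when \eqref{eq:CM} reduces to ordinary differential equations. This covers solutions with $\mathrm{SU}(2)$ symmetry \cite{LO}, and toric solutions whose K\"ahler base is of Calabi type \cite{LNO1}, is separable \cite{LNO2}, or carries a conformal Killing--Yano form \cite{CKY}. When $a=b$ these results also require an analytic horizon. The question whether toric symmetry alone is enough is recorded as open in \cite{CKY}.

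Our first result removes the assumptions of symmetry and analyticity for almost all horizons. We call two solutions \emph{equivalent} if they are related by an isometry that preserves the Maxwell field and, up to a constant factor, the supersymmetric Killing field.

\begin{thm}\label{thm:main}
There is a countable union $\mathcal E\subset\mathcal P$ of proper real-analytic subsets, hence a null set, with the following property. Let $(M,g,F)$ be a smooth supersymmetric solution of minimal gauged supergravity containing a horizon with parameters $(a,b)\notin\mathcal E$. Then the universal cover of a neighbourhood of the horizon is equivalent to a neighbourhood of the horizon in the CCLP black hole with these parameters, or in its near-horizon geometry. Moreover, $(a,a)\notin\mathcal E$ whenever $a$ is transcendental.
\end{thm}

In Section 5 we deduce a global statement (Corollary \ref{cor:global}): a non-singular exterior of such a horizon is a finite quotient of the CCLP exterior or of the near-horizon exterior. It therefore contains no second horizon, and the horizon has the same topology as infinity.

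The proof has three parts. In Section 3 we compute the indicial polynomial of \eqref{eq:CM} on the Gutowski--Reall cones and define $\mathcal E$. In Section 4 we show that, outside $\mathcal E$, the Taylor series at the horizon is that of a known solution. In Section 5 we prove that the Taylor series determines the solution. The expansion transverse to an extremal horizon was introduced by Li and Lucietti \cite{LL}. It was carried to all orders, for analytic static solutions, by Katona and Lucietti \cite{KL} and by Katona \cite{Kat}, who also needs a genericity condition; see further \cite{Zhou}. The tendency of non-integer exponents to spoil the smoothness of extremal horizons in AdS was emphasized in \cite{HKS}. For unique continuation we combine the resolvent method of Agmon and Nirenberg \cite{AN} with a coupled system of elliptic and transport equations, as in \cite{Ale,Kot}. The torus symmetry of the near-horizon geometry gives a resolvent bound just strong enough for this.

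In Section 6 we show that $\mathcal E$ cannot be taken empty, even for toric solutions.

\begin{thm}\label{thm:counter}
For a dense set of $a\in(0,1)$ there is a real-analytic toric supersymmetric solution, defined near a horizon with cross-section $S^3$ and parameters $(a,a)$, whose exterior is nowhere locally equivalent to a CCLP black hole or to a CCLP near-horizon geometry.
\end{thm}

Thus, in the local form in which the theorems of \cite{LO,LNO1,LNO2,CKY} are stated, uniqueness holds for almost every horizon and fails for some. We do not know whether the solutions of Theorem \ref{thm:counter} extend to asymptotically AdS$_5$ spacetimes, so the global question for parameters in $\mathcal E$ remains open. Horizons of finite differentiability are not covered by our results.

\section{Preliminaries}

In this section we fix the notation and state the results that we take from the literature. We use the conventions of \cite{LNO1}, with AdS radius one.

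The field equations for a Lorentzian metric $g$ and a closed $2$-form $F$ on $M^5$ are
\begin{equation}\label{eq:field}
\Ric_{\mu\nu}=2F_{\mu\alpha}F_\nu{}^\alpha-\tfrac13(F_{\alpha\beta}F^{\alpha\beta}+12)g_{\mu\nu},\qquad d{*F}+\tfrac2{\sqrt3}F\wedge F=0 .
\end{equation}
A solution is \emph{supersymmetric} if it carries a Killing spinor. The bilinears of the spinor give a smooth function $f$, a Killing field $V$ preserving $F$, and a closed $2$-form $\Omega$, with $g(V,V)=-f^2$ and $\iota_V\Omega=0$.

\begin{thm}[\cite{GG,CM}]\label{thm:GG}
Where $f>0$, write $V=\partial_v$ and $g=-f^2(dv+\omega)^2+f^{-1}h$. Then $h$ is a K\"ahler metric with K\"ahler form $\Omega$. If $\mathcal R$ is its Ricci form, then
\begin{gather}
f=-24/R,\qquad F=\tfrac{\sqrt3}2\,d\big(f(dv+\omega)\big)+\tfrac1{2\sqrt3}\mathcal R,\label{eq:fF}\\
(d\omega)^{1,1}=\Theta:=\tfrac1{48}\Big(R\,\mathcal R-\big(\tfrac12\nabla^2R+\tfrac23|\Ric|^2-\tfrac1{12}R^2\big)\Omega\Big).\label{eq:Theta}
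\end{gather}
Conversely, a K\"ahler metric with $R<0$ and a $1$-form $\omega$ satisfying \eqref{eq:Theta} define a supersymmetric solution. The integrability condition $\partial\bar\partial\Theta=0$ is equation \eqref{eq:CM}.
\end{thm}

We call $h$ the \emph{base} and denote its complex structure by $J$. Set $S=R/2$ and $\Delta=h^{i\bar j}\partial_i\partial_{\bar j}$, and let $\det\Ric$ be the complex determinant of the Ricci endomorphism. Dividing \eqref{eq:CM} by $4$, we obtain
\begin{equation}\label{eq:Q}
\mathcal Q(h):=\Delta\big(\Delta S-\tfrac43\det\Ric\big)+R^{i\bar j}S_{i\bar j}+h^{i\bar j}S_iS_{\bar j}=0 .
\end{equation}

A \emph{horizon} is a smooth null hypersurface $\R\times\Sigma$ generated by $V$, with $\Sigma$ compact and connected. Near it there are Gaussian null coordinates $(v,\lambda,x)$, $x\in\Sigma$, in which $V=\partial_v$ and
\begin{equation}\label{eq:GNC}
g=-\lambda^2D^2dv^2+2\,dv\,(d\lambda+\lambda\beta)+\gamma,\qquad f=\lambda D .
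\end{equation}
Here $D,\beta,\gamma$ are a function, a $1$-form and a metric on $\Sigma$, depending smoothly on $\lambda$ \cite{GR}. Freezing them at $\lambda=0$ gives the \emph{near-horizon geometry}.

\begin{defn}
A horizon has \emph{parameters} $(a,b)\in\mathcal P$ if $(D,\beta,\gamma)|_{\lambda=0}$, lifted to the universal cover of $\Sigma$, are the data of the CCLP black hole with these parameters.
\end{defn}

By \cite{KLR,GGPS,GGS}, every horizon with $\pi_1(\Sigma)$ finite has parameters, possibly after reversing time and the sign of $F$. We pass to the universal cover, so that $\Sigma=S^3=\mathrm{SU}(2)$ and $D>0$. For $\lambda>0$, equation \eqref{eq:GNC} gives
\begin{equation}\label{eq:base}
h=\lambda\Big(D\gamma+D^{-1}\big(\tfrac{d\lambda}\lambda+\beta\big)^2\Big),\qquad
\omega=-\frac1{\lambda D^2}\big(\tfrac{d\lambda}\lambda+\beta\big),\qquad |\omega|_h^2=f^{-3}.
\end{equation}

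Let $E=\lambda\partial_\lambda$, and let $e_2,e_3,e_4$ be a left-invariant frame of $S^3$. A tensor $T$ on $C=(0,\infty)\times S^3$ has \emph{degree} $d$ if $\mathcal L_ET=d\,T$. It is \emph{flat} if it vanishes to infinite order at $\lambda=0$. In the frame $(E,e_2,e_3,e_4)$ the components of $\lambda^{-1}h$ and $\lambda\omega$ are smooth up to $\lambda=0$. So are those of $\lambda^{-1}\Omega$, because $\Omega$ is smooth across the horizon and has constant $h$-norm. Hence $h$, $\Omega$, $J$ and $\omega$ have Taylor series in tensors of integer degree, starting in degrees $1,1,0$ and $-1$. We denote the leading terms by $h_0,\Omega_0,J_0,\omega_0$.

We now describe the known solutions. Fix $(a,b)\in\mathcal P$. For $\eps\in\R$, let $g_\eps$ be obtained from the CCLP metric \eqref{eq:GNC} by evaluating $D,\beta,\gamma$ at $\eps\lambda/4$. Then $g_0$ is the near-horizon geometry. For $\eps\ne0$, the map $(v,\lambda)\mapsto(4v/\eps,\eps\lambda/4)$ identifies $g_\eps$ with the black hole, and we pull back $F$ accordingly. Put
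\[
w_1=\frac{1-a^2}{(1+a+b)^2},\qquad w_2=\frac{1-b^2}{(1+a+b)^2},\qquad N=\frac{1+\eta}2w_1+\frac{1-\eta}2w_2 .
\]
On $S^3$, with $\eta\in[-1,1]$ and the angles $\vartheta_1,\vartheta_2$ of the standard $T^2$-action, consider
\[
\theta=\frac{1-\eta}{w_1}d\vartheta_1+\frac{1+\eta}{w_2}d\vartheta_2,\qquad
g^T=\frac{d\eta^2}{(1-\eta^2)N}+(1-\eta^2)N\Big(\frac{d\vartheta_2}{w_2}-\frac{d\vartheta_1}{w_1}\Big)^2 .
\]
The metric $g_S=\theta^2+g^T$ is homothetic to a Sasaki metric. We write $\xi$ for the Reeb field of $\theta$. The Gauss curvature of $g^T$ is $K=\frac12(w_1+w_2)+\frac32(w_1-w_2)\eta<1$.

\begin{prop}[\cite{CCLP,GR,CM,LNO1}]\label{prop:CCLP}
The solutions $g_\eps$ are analytic and $T^2$-invariant, and their near-horizon data depend analytically on $(a,b)$. The base of $g_\eps$ is $T^2$-equivariantly isometric to
\begin{equation}\label{eq:Calabi}
h_\eps=\frac{d\rho^2}{\rho(1+\eps\rho)}+\rho(1+\eps\rho)\theta^2+\rho\,g^T,
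\end{equation}
with K\"ahler form $\pm d(\rho\theta)$ and horizon at $\rho=0$. If $a=b$, the solutions are $\mathrm U(2)$-invariant, $K=w_1=w_2=:\kappa\in(0,1)$, and $D^2=3(1+3\kappa)/(1-\kappa)$ on the horizon.
\end{prop}

The Ricci endomorphism of \eqref{eq:Calabi} has the eigenvalues
\begin{equation}\label{eq:eigen}
-\tfrac32\eps\qquad\text{and}\qquad (K-1)\rho^{-1}-\tfrac32\eps .
\end{equation}
The first belongs to the \emph{vertical} plane spanned by $\partial_\rho$ and $\xi$, and the second to its \emph{horizontal} complement.

\begin{rmk}
The parameters determine $J_0$ as well as $h_0$. A parallel complex structure preserves both Ricci eigenspaces, and the horizontal one is not parallel since it is not integrable. So $J_0$ is unique up to sign, and \eqref{eq:Theta} fixes the sign. In particular, $J_0$ depends analytically on $(a,b)$.
\end{rmk}

Up to conjugation, the functions
\[
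z_1=\big(\rho^{w_1}(1-\eta)/N\big)^{1/2}e^{i\vartheta_1},\qquad z_2=\big(\rho^{w_2}(1+\eta)/N\big)^{1/2}e^{i\vartheta_2}
\]
identify $(C,J_0)$ with $\C^2\setminus\{0\}$. The field $E$ is holomorphic and commutes with $T^2$, so its flow is $z_j\mapsto e^{s\alpha_j}z_j$. The numbers $\alpha_j\in\C$ depend analytically on $(a,b)$. Since $E$ and $\rho\partial_\rho$ both scale the cone $h_0$ with weight one,
\begin{equation}\label{eq:E}
E=\rho\partial_\rho+Z,\qquad Z\in\mathrm{Lie}(T^2),\qquad \Re\alpha_j=w_j/2>0 .
\end{equation}
If $a=b$, then $Z=c\,\xi$ by symmetry. Comparing $h_0(E,E)=\lambda/D=\rho(1+c^2)$ with $\lambda D=f=12\rho/(1-\kappa)$, we find
\begin{equation}\label{eq:c}
c^2=\frac{3(1-\kappa)}{1+3\kappa}.
\end{equation}

\section{Non-resonant horizons}

In this section we define the set $\mathcal E$ and prove that it is small. For $\phi\in C^\infty(C)$, let $L\phi$ be the derivative of $\mathcal Q$ at $\Omega_0$ in the direction $i\partial\bar\partial\phi$. The principal part of $L$ is $-\Delta^4$, and $L$ lowers degrees by four. Hence, for each integer $n\ge1$,
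\[
L_nu:=\lambda^{3-n}L(\lambda^{n+1}u)
\]
is an elliptic operator on $S^3$.

\begin{defn}
The parameters $(a,b)$ are \emph{non-resonant} if the following hold:
\begin{itemize}
\item[(N1)] $m_1\alpha_1+m_2\alpha_2$ is not a positive integer for any $(m_1,m_2)\in\mathbb Z^2$;
\item[(N2)] $\dim\ker L_1\le1$, and $\ker L_n=0$ for all $n\ge2$.
\end{itemize}
We denote by $\mathcal E$ the set of the remaining parameters.
\end{defn}

When $a=b$, the operator $L$ can be diagonalized. Let $\Delta_S$ be the Laplacian of $g_S$. The space $L^2(S^3)$ is spanned by matrix coefficients $Y$ of spin $j\in\frac12\mathbb N$ and charge $m\in\{-j,\dots,j\}$, for which
\[
\xi Y=iqY,\qquad(\Delta_S-\xi^2)Y=-\mu Y,\qquad q=\kappa m,\qquad \mu=\kappa\big(j(j+1)-m^2\big).
\]

\begin{lem}\label{lem:P}
Let $a=b$ and $\nu\in\C$, and set $k=\kappa-1$ and $x=\nu^2-\mu-q^2$. Then $L(\rho^{1+\nu}Y)=-\frac1{16}P\rho^{\nu-3}Y$, where
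\begin{align}
P={}&\big((x+2)^2-9\nu^2\big)(x^2-\nu^2)+4k^2(\mu^2-q^2)\label{eq:P}\\
&+k\Big[8\big(x^2+2x-\nu^2(2x+1)\big)+4\mu(4-x^2-3\nu^2)-\tfrac83(x+\mu)\big((x+2)^2-9\nu^2\big)\Big].\notag
\end{align}
If $q=0$ and $y=\nu\sqrt{(1+2\kappa)/3}$, this becomes
\begin{equation}\label{eq:P0}
P=(x^2+2\kappa x-3y^2)^2-4y^2(x-1)^2 .
\end{equation}
\end{lem}

\begin{proof}
The vertical and horizontal diagonal entries of the complex Hessian are
\[
\Dv=\frac{(\rho\partial_\rho)^2+\xi^2}{2\rho},\qquad \Dh=\frac{\rho\partial_\rho+\Delta_S-\xi^2}{2\rho},
\]
and $\Delta=\Dv+\Dh$. On the cone $S=k/\rho$ has vertical gradient. The tensors $R_{i\bar j}$ and $S_{i\bar j}$ are diagonal, with entries $(0,S)$ and $\frac S{2\rho}(1,-1)$. In particular $W:=\Delta S-\frac43\det\Ric$ vanishes.

Put $\psi=\Delta\phi$. From $\dot h_{i\bar j}=\phi_{i\bar j}$ and $\dot R_{i\bar j}=-\psi_{i\bar j}$ we see that the vertical Ricci eigenvalue varies by $-\Dv\psi$, and that
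\begin{align*}
\dot S&=-\Delta\psi-S\Dh\phi,\\
\dot W&=\Delta\dot S-\tfrac S{2\rho}(\Dv-\Dh)\phi+\tfrac43S\Dv\psi,\\
L\phi&=\Delta\dot W+\Big[S\Dh\dot S-\tfrac S{2\rho}(\Dv-\Dh)\psi+\tfrac{S^2}\rho\Dh\phi\Big]-\Big[S\partial_\rho\dot S+\tfrac{S^2}{2\rho}\Dv\phi\Big].
\end{align*}
The two brackets come from the last two terms of \eqref{eq:Q}. On $\rho^pY$, the operators $2\rho\Dv$ and $2\rho\Dh$ act as $p^2-q^2$ and $p-\mu$. For $p=\nu+1,\nu,\nu-1,\nu-2$ the sum of these numbers is
\[
x+3\nu+2,\qquad x+\nu,\qquad x-\nu,\qquad x-3\nu+2 .
\]
Substituting and collecting powers of $k$ gives \eqref{eq:P}. Setting $q=0$ and $\mu=\nu^2-x$ gives \eqref{eq:P0}.
\end{proof}

\begin{rmk}
For $j=0$ we get $P=\nu^2(\nu^2-1)^2\big(\nu^2-\frac43(1+2\kappa)\big)$. The root $\nu=1$ corresponds to the black hole. The largest root lies between $1$ and $2$, in agreement with the horizons of class $C^1$ but not $C^2$ found in \cite{LO}.
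\end{rmk}

\begin{prop}\label{prop:generic}
If $a$ is transcendental, then $(a,a)\notin\mathcal E$. The set $\mathcal E$ is a countable union of proper real-analytic subsets of $\mathcal P$.
\end{prop}

\begin{proof}
Let $a=b$ be transcendental. Then so are $\kappa$ and $c$. We have $\alpha_1=\alpha_2=\frac\kappa2(1\pm ic)$ with $c\neq0$, so (N1) holds.

By \eqref{eq:E}, the function $\rho^{1+\nu}Y$ has degree $n+1$ exactly when $\nu=n-icq$. For this $\nu$ and fixed $n,j,m$, equation \eqref{eq:c} shows that $P$ is a rational function of $c$ with coefficients in $\mathbb Q(i)$. It therefore suffices to prove that this function is not identically zero, unless $n=1$ and $j=0$.

Let $\kappa\to0$. Then $c^2\to3$, and $\mu$ and $q$ are $O(\kappa)$. Thus
\[
P\longrightarrow n^2(n^2-1)^2\big(n^2-\tfrac43\big),
\]
which is non-zero for $n\ge2$. For $n=1$, put $\delta=\nu^2-1=-2icq+O(\kappa^2)$. Expanding \eqref{eq:P} gives
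\[
P=-\tfrac13\delta^2-\tfrac43\delta\mu+\tfrac83\mu^2-4q^2+O(\kappa^3).
\]
Since $\delta^2=-12q^2+O(\kappa^3)$, we obtain $\Re P=\frac83\mu^2+O(\kappa^3)$. As $\mu/\kappa$ is a positive constant for $j>0$, this proves (N2).

For the second claim, each equation $m_1\alpha_1+m_2\alpha_2=n$ defines an analytic subset of $\mathcal P$. The operators $L_n:H^8(S^3)\to L^2(S^3)$ form an analytic Fredholm family, so the sets $\{\dim\ker L_n>r\}$ are analytic too. The countably many sets that make up $\mathcal E$ are proper by the first claim. They are null because $\mathcal P$ is connected.
\end{proof}

\section{Taylor series at the horizon}

Throughout this section $(a,b)$ is non-resonant. We first solve the $\bar\partial$-equation among homogeneous tensors on $(C,J_0)=\C^2\setminus\{0\}$.

\begin{lem}\label{lem:dbar}
Let $n\ge1$ be an integer and $d\in\{n+1,\,n+\alpha_1,\,n+\alpha_2\}$. Every $\bar\partial$-closed $(0,1)$-form $\zeta$ of degree $d$ equals $\bar\partial u$ for a function $u$ of degree $d$. Moreover, there is no non-zero holomorphic $2$-form of integer degree.
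\end{lem}

\begin{proof}
The \v Cech description identifies $H^1(\C^2\setminus\{0\},\mathcal O)$ with a space of Laurent series in the monomials $z_1^{-m_1}z_2^{-m_2}$, $m_1,m_2\ge1$. These have degrees with negative real part, while $\Re d>0$. Hence $[\zeta]=0$, say $\zeta=\bar\partial u'$.

The function $(E-d)u'$ is holomorphic, and so entire by Hartogs' theorem. The numbers $m_1\alpha_1+m_2\alpha_2-d$ with $m_1,m_2\ge0$ are non-zero by (N1) and tend to infinity. Dividing Taylor coefficients by them, we find an entire $u''$ with $(E-d)u''=(E-d)u'$. We take $u=u'-u''$.

Finally, $z_1^{m_1}z_2^{m_2}dz_1\wedge dz_2$ has degree $(m_1+1)\alpha_1+(m_2+1)\alpha_2$. This has positive real part, so it is not an integer by (N1).
\end{proof}

\begin{prop}\label{prop:formal}
Let $(g,F)$ be a smooth supersymmetric solution with a horizon with parameters $(a,b)$. Then, for some $\eps\in\R$, there are Gaussian null coordinates in which $g-g_\eps$ and $F-F_\eps$ are flat.
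\end{prop}

\begin{proof}
The proof consists of four steps.

\medskip\noindent\textbf{Step 1: infinitesimal deformations.}
Consider pairs $(\dot\Omega,\dot J)$ of degrees $(n+1,n)$ that solve the linearizations, at the cone, of the K\"ahler conditions and of \eqref{eq:Q}. Let $\mathcal D_n$ be the space of such pairs modulo Lie derivatives along vector fields of degree $n$.

The tensor $\dot J$ corresponds to a $\bar\partial$-closed form $\sum\zeta^j\otimes\partial_{z_j}$, with $\zeta^j$ of degree $n+\alpha_j$. By Lemma \ref{lem:dbar} we may subtract a Lie derivative and assume $\dot J=0$. Then $\dot\Omega$ is a closed real $(1,1)$-form, equal to $d\zeta$ with $\zeta=\iota_E\dot\Omega/(n+1)$. Applying the lemma to $\zeta^{0,1}$, we get $\dot\Omega=i\partial\bar\partial\phi$ with $\phi$ real of degree $n+1$ and $L\phi=0$. Thus $\dim\mathcal D_n\le\dim\ker L_n$.

By (N2), $\mathcal D_n=0$ for $n\ge2$ and $\dim\mathcal D_1\le1$. The first correction to the cone in the Taylor series of $(\Omega_\eps,J_\eps)$ is linear in $\eps$. It is not a Lie derivative when $\eps\neq0$, since by \eqref{eq:eigen} it changes the zero Ricci eigenvalue. Hence it spans $\mathcal D_1$.

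\medskip\noindent\textbf{Step 2: the base.}
Choose $\eps$ so that the first corrections of $(\Omega,J)$ and $(\Omega_\eps,J_\eps)$ have the same class in $\mathcal D_1$. Suppose that the two series agree in their first $n$ terms. The difference of the next terms solves the linearized equations and has zero class in $\mathcal D_n$. It can therefore be removed by the time-one flow of a vector field of degree $n$, which leaves the earlier terms unchanged.

These fields have the form $\lambda^n(u\,\lambda\partial_\lambda+X)$, with $u$ a function and $X$ a vector field on $S^3$. So their flows are smooth across $\lambda=0$, and the infinite composition converges as a Taylor series. By Borel's lemma it is the Taylor series of a diffeomorphism $(\lambda,x)\mapsto(\lambda+O(\lambda^2),x+O(\lambda))$. After pulling back by it, $\Omega-\Omega_\eps$, $J-J_\eps$ and $h-h_\eps$ are flat. Hence so are $f-f_\eps$ and $\Theta-\Theta_\eps$.

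\medskip\noindent\textbf{Step 3: the form $\omega$.}
The Taylor series of $\omega-\omega_\eps$ is $\sum_{d\ge0}\zeta_d$, with $\zeta_d$ of degree $d$. By \eqref{eq:Theta}, the first non-zero $d\zeta_d$ would have no $(1,1)$-part with respect to $J_0$. Being closed, it would be the real part of a holomorphic $2$-form of degree $d$, contrary to Lemma \ref{lem:dbar}. So every $\zeta_d$ is closed.

For $d\geq1$, it follows that $\zeta_d$ is the differential of $\zeta_d(E)/d$. For $d=0$ we use the identity $|\omega|_h^2=f^{-3}$, which holds for both solutions and gives $h_0(\omega_0,\zeta_0)=0$. By \eqref{eq:base}, $\omega_0$ is proportional to $h_0(E,\cdot)$. Thus $\zeta_0(E)=0$, and $\zeta_0$ is the pull-back of a closed, hence exact, form on $S^3$. By Borel's lemma, $\omega-\omega_\eps-d\chi$ is flat for a function $\chi$ which is smooth across $\lambda=0$.

\medskip\noindent\textbf{Step 4: conclusion.}
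Replace $v$ by $v+\chi$. By Theorem \ref{thm:GG}, the smooth tensors $g-g_\eps$ and $F-F_\eps$ are now flat. Construct Gaussian null coordinates for $g$ from the cross-section $\{v=\lambda=0\}$. The transverse null geodesics of $g$ and $g_\eps$ agree to infinite order, so the new coordinates differ from the present ones by flat terms.
\end{proof}

\section{Unique continuation}

In this section we show that the flat differences in Proposition \ref{prop:formal} vanish. The horizon is at infinite distance, and we treat it as the end of a cylinder.

\subsection{Systems on a cylinder}

Let $g_S$ be a $T^2$-invariant metric on $S^3$, and let $Z\in\mathrm{Lie}(T^2)$. Let $U,W$ be smooth functions on $[t_0,\infty)\times S^3$ with values in finite-dimensional unitary $T^2$-modules. We consider systems
\begin{equation}\label{eq:system}
(\partial_t^2+\Delta_S+\mathcal L)U=\mathcal B(U,\partial U,W),\qquad(\partial_t+Z)W=\mathcal C(U,\partial U,W).
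\end{equation}
Here $\mathcal L$ is a real scalar operator of second order whose coefficients are $O(e^{-t})$ with all derivatives. The maps $\mathcal B,\mathcal C$ are pointwise linear, and they differ by $O(e^{-t})$ from $t$-independent, $T^2$-equivariant ones. We say that a function \emph{decays rapidly} if it is $O(e^{-\tau t})$ for every $\tau$, together with all its derivatives.

\begin{prop}\label{prop:UC}
A rapidly decaying solution of \eqref{eq:system} vanishes for large $t$.
\end{prop}

We need two lemmas. Put $\Lambda=\sqrt{-\Delta_S}$.

\begin{lem}\label{lem:count}
Fix $r>0$. On the scalar functions of a given $T^2$-weight $m$, the operator $\Lambda$ has $O(\tau^{3/4})$ eigenvalues in $[\tau-r,\tau+r]$, uniformly in $m$.
\end{lem}

\begin{proof}
Write $g_S=ds^2+g_s$, where $s\in[0,\ell]$ and $g_s$ is the metric of the orbit. Let $A(s)$ be the volume of the orbit, $V_m=|m|^2_{g_s^{-1}}$, and $s_*=\min(s,\ell-s)$. Then $A\asymp s_*$ and $|\partial_sg_s|\le Cg_s/s_*$. We must count eigenvalues of the form $\int(|u'|^2+V_m|u|^2)A\,ds$ in $L^2(A\,ds)$.

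Cut $[0,\ell]$ into two end intervals of length $\tau^{-1/4}$ and $O(\tau^{3/4})$ intervals $I$ of length comparable to $\tau^{-3/4}$. On an end interval, drop $V_m\ge0$ and compare with radial functions on a disc. This leaves $O(\tau^{3/4})$ Neumann eigenvalues below $2\tau^2$.

On each $I$, the functions $A$ and $V_m$ are constant up to a factor $1+O(\tau^{-1/2})$. Fix $s_I\in I$. The number of Dirichlet or Neumann eigenvalues on $I$ below $\tau^2+O(\tau)$ is
\[
\frac{|I|}\pi\sqrt{\big(\tau^2-V_m(s_I)+O(\tau^{3/2})\big)_+}+O(1)=\frac{|I|}\pi\sqrt{\big(\tau^2-V_m(s_I)\big)_+}+O(1).
\]
Dirichlet--Neumann bracketing now shows that the counting functions at $(\tau-r)^2$ and $(\tau+r)^2$ differ by $O(\tau^{3/4})$.
\end{proof}

Let $\mathcal M(U,W)=0$ be the $t$-independent system obtained from \eqref{eq:system} by dropping the terms $O(e^{-t})$.

\begin{lem}\label{lem:resolvent}
For every large $\tau$ there is $\tau'\in[\tau,\tau+1]$ such that
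\[
\sum_{l\le2}\|e^{\tau't}\partial^lU\|_{L^2}+\|e^{\tau't}W\|_{L^2}\le\exp(\tau^{4/5})\,\|e^{\tau't}\mathcal M(U,W)\|_{L^2}
\]
for all rapidly decaying $(U,W)$ on $\R\times S^3$ that vanish for $t\ll0$.
\end{lem}

\begin{proof}
By Plancherel's theorem, we may replace $\partial_t$ by $-\nu$ and prove the corresponding bound on $S^3$, uniformly on the line $\Re\nu=\tau'$.

Since $Z$ is skew-adjoint, the operator acting on $W$ in the second equation has an inverse of norm at most one when $\Re\nu$ is large. Eliminating $W$ leaves the operator
\[
\nu^2-\Lambda^2-\mathcal K_0(\nu),\qquad\|\mathcal K_0(\nu)u\|\le C\big(|\nu|\,\|u\|+\|\Lambda u\|\big).
\]
As $|\nu+s|^2\ge|\nu|^2+s^2$ for $s\ge0$, it factors as $G(\nu)(\nu+\Lambda)$, with
\[
G(\nu)=\nu-\Lambda-\mathcal K(\nu),\qquad\|\mathcal K(\nu)\|\le M .
\]
The family $\mathcal K$ is holomorphic and equivariant, and $M$ does not depend on $\nu$. Note that
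\begin{equation}\label{eq:far}
\|G(\nu)^{-1}\|\le(|\Im\nu|-M)^{-1}\qquad\text{for }|\Im\nu|\ge M+1 .
\end{equation}
It suffices to find $\tau'$ such that $\|G(\nu)^{-1}\|\le\exp(C\tau^{3/4}\log\tau)$ on the remaining segment of the line. Indeed, $\Lambda G^{-1}=(\nu-\mathcal K)G^{-1}-1$, so the derivatives of $U$, and then $W$, cost only further factors $C\tau$.

Set $\nu_0=\tau+i(M+1)$, $r_0=2M+3$ and $r=6r_0$. All the segments in question lie in the disc $|\nu-\nu_0|\le r_0$. Let $\Pi$ be the spectral projection of $\Lambda$ onto $[\tau-r,\tau+r]$, and let $G_1=G+ir\Pi$. For $|\nu-\nu_0|\le4r_0$, the spectrum of the normal operator $\nu-\Lambda+ir\Pi$ is at distance at least $r_0$ from zero. Hence $\|G_1^{-1}\|\le1$ there, and
\[
G=(1-ir\Pi G_1^{-1})G_1 .
\]
All these operators preserve the $T^2$-weight spaces. The projection $\Pi$ is non-zero on $O(\tau^2)$ of them, and on each it has rank at most $p=C\tau^{3/4}$ by Lemma \ref{lem:count}.

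Let $\delta_m(\nu)$ be the determinant of $1-ir\Pi G_1^{-1}$ on the space of weight $m$. It is holomorphic, and $|\delta_m|\le(1+r)^p$. At $\nu_0$ the inverse operator is $1+ir\Pi G^{-1}$, so $|\delta_m(\nu_0)|\ge(1+r)^{-p}$ by \eqref{eq:far}. By Jensen's formula, $\delta_m$ has $O(p)$ zeros $\nu_l$ with $|\nu_l-\nu_0|<2r_0$. Dividing by their Blaschke product and using Harnack's inequality, we get
\[
|\delta_m(\nu)|\ge e^{-Cp}\prod_l|\nu-\nu_l|\qquad\text{for }|\nu-\nu_0|\le r_0 .
\]
For all weights together there are fewer than $\tau^3$ zeros. Choose $\tau'$ at distance at least $\tau^{-4}$ from their real parts. Then $|\delta_m|\ge\exp(-Cp\log\tau)$ on the segment. The required bound follows from the inequality $\|(1+T)^{-1}\|\le(1+\|T\|)^p/|\det(1+T)|$, valid for operators $T$ of rank at most $p$ \cite[Chapter V]{GK}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:UC}]
\textbf{Step 1: decay faster than any Gaussian.}
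Let $\chi$ be a smooth function with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Apply Lemma \ref{lem:resolvent} to $\chi(t-T)(U,W)$, with $T=2\tau^{4/5}$. The terms $O(e^{-t})$ of \eqref{eq:system} are absorbed by the left-hand side, since $e^{-T}\exp(\tau^{4/5})\to0$. The terms containing derivatives of $\chi$ are bounded and supported in $[T,T+1]$. Therefore
\[
\|(U,\partial U,\partial^2U,W)\|_{L^2(t\ge2T)}\le C\exp\big(T/2-\tau(T-1)\big)\le\exp(-c_0T^{9/4})
\]
for some $c_0>0$ and all large $T$. In particular, $e^{\sigma t^2}(U,\partial U,\partial^2U,W)\in L^2$ for every $\sigma$.

\medskip\noindent\textbf{Step 2: a Carleman estimate.}
The principal symbol of the first equation defines a metric $\hat g=dt^2+g_S+O(e^{-t})$. Let $\hat\Delta$ be its Laplacian, and let $\varphi=\sigma t^2/2$ with $\sigma\ge1$. Take a real function $u$ with compact support in $\{t\ge T_0\}$, and set $y=e^\varphi u$.

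The symmetric part of $e^\varphi\hat\Delta e^{-\varphi}$ is $\mathsf S=\hat\Delta+|\nabla\varphi|^2$. Moreover, $\mathrm{Hess}\,\varphi=\sigma(dt^2+O(te^{-t}))$. If $T_0$ is large, independently of $\sigma$, the usual commutator identity gives
\begin{align*}
\|e^\varphi\hat\Delta u\|^2&\ge\|\mathsf Sy\|^2+\int\Big(4\,\mathrm{Hess}\,\varphi(\nabla y,\nabla y)+4\,\mathrm{Hess}\,\varphi(\nabla\varphi,\nabla\varphi)y^2-(\hat\Delta^2\varphi)y^2\Big)\\
&\ge\|\mathsf Sy\|^2+3\sigma^3\|ty\|^2-\tfrac\sigma2\|\nabla y\|^2 .
\end{align*}
On the other hand,
\[
\sigma\|\nabla y\|^2=\sigma\||\nabla\varphi|y\|^2-\sigma\langle\mathsf Sy,y\rangle\le2\sigma^3\|ty\|^2+\|\mathsf Sy\|^2 .
\]
Combining the two inequalities, we obtain
\[
\sigma\big(\|e^\varphi u\|^2+\|e^\varphi\nabla u\|^2\big)\le C\|e^\varphi\hat\Delta u\|^2 .
\]
Since $\partial_t+Z$ is skew-adjoint for the product volume, we also have $\sigma\|e^\varphi u\|\le C\|e^\varphi(\partial_t+Z)u\|$.

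\medskip\noindent\textbf{Step 3: conclusion.}
By Step 1, both estimates apply to the components of $\chi(t-T_0)(U,W)$. For large $\sigma$ the terms $\mathcal B$ and $\mathcal C$ are absorbed, and we find
\[
\|e^\varphi(U,W)\|_{L^2(t\ge T_0+1)}\le Ce^{\varphi(T_0+1)},
\]
with $C$ independent of $\sigma$. Letting $\sigma\to\infty$ proves the claim.
\end{proof}

\subsection{The uniqueness theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The assertions on $\mathcal E$ are Proposition \ref{prop:generic}. By Proposition \ref{prop:formal}, we may assume that $g$ and $g_\eps$ both have the form \eqref{eq:GNC}, and that $g-g_\eps$ and $F-F_\eps$ are flat. We show that these differences vanish for small $\lambda>0$. The argument uses only \eqref{eq:field} and \eqref{eq:GNC}, so it also applies to $\lambda<0$ after the change $(v,\lambda)\mapsto(-v,-\lambda)$.

Consider the frame $e_0=\lambda^{-1}\partial_v$, $e_1=E$, $e_2,e_3,e_4$. Its structure functions are constant, $T^2$ acts on it by constant rotations, and $e_0$ annihilates $V$-invariant functions. The components of $g$ and $g^{-1}$ in this frame are smooth up to $\lambda=0$. So are those of $F$, because $\iota_VF$ is a constant multiple of $df$ and $f=\lambda D$. Hence the same is true for
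\[
\mathcal W=(F,\nabla F,\nabla^2F,\Rm,\nabla\Rm).
\]
Equations \eqref{eq:field} and the Bianchi identities give, schematically,
\[
\Box F=\Rm*F+F*\nabla F,\qquad\Box\Rm=\Rm*\Rm+\nabla^2(F*F).
\]
Differentiating, we see that $\Box\mathcal W$ is a universal polynomial in $\mathcal W$ and $\nabla\mathcal W$.

Write $\partial$ for derivatives along $e_1,\dots,e_4$. Let $U$ and $H$ be the components of $\mathcal W-\mathcal W_\eps$ and $g-g_\eps$, and set
\[
W=\big(\partial^lH,\ \partial^le_1H\big)_{l\le2}.
\]
On $V$-invariant functions, $\Box$ has principal symbol $fh^{-1}$. Subtracting the two wave equations, we find that $fh^{ij}e_ie_jU$ is a linear combination of $U$, $\partial U$ and $W$.

Next, $\partial_\lambda$ is the gradient of $v$ and is null. The Riccati equation for the Hessian of $v$ reads
\[
\partial_\lambda^2g_{\mu\nu}=\tfrac12g^{\alpha\beta}\,\partial_\lambda g_{\mu\alpha}\,\partial_\lambda g_{\nu\beta}-2\,\Rm(\partial_\mu,\partial_\lambda,\partial_\lambda,\partial_\nu).
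\]
Multiplying by $\lambda^2$, passing to our frame and subtracting, we express $e_1^2H$ linearly through $H$, $e_1H$ and $\Rm-\Rm_\eps$. Since $U$ contains $\nabla\Rm-(\nabla\Rm)_\eps$, the first two derivatives of $\Rm-\Rm_\eps$ are linear in $U$, $\partial U$ and $W$. Thus $e_1W$ is linear in $U$, $\partial U$ and $W$ as well.

All the coefficients in these two equations are smooth up to $\lambda=0$. There they equal the coefficients of the linearization at the near-horizon geometry, and so are $T^2$-equivariant.

Let $\rho$ be the radial function of the cone $h_0$, and let $t=-\log\rho$, so that $h_0=\rho(dt^2+g_S)$. By \eqref{eq:E}, the product coordinates of the cone differ from coordinates constant along $E$ by the flow $\exp(\pm tZ)\in T^2$. Pass to the product coordinates, rotate the components of $U$ and $W$ by the same element of $T^2$, and multiply the first equation by $\rho/f$. Equivariant coefficients remain independent of $t$, and $e_1$ becomes $-\partial_t+Z$. We obtain a system \eqref{eq:system}, with $-Z$ in place of $Z$, of which $(U,W)$ is a rapidly decaying solution. By Proposition \ref{prop:UC}, $g=g_\eps$ and $F=F_\eps$ for small $\lambda>0$.
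\end{proof}

We now pass to the whole exterior. The hypothesis on curves below excludes singularities and removed points. It allows further horizons and ergosurfaces, where $f\to0$, and it prescribes no asymptotics.

\begin{cor}\label{cor:global}
In the setting of Theorem \ref{thm:main}, let $M_+=\R\times B$ be a connected region in which $f>0$, containing the side $\lambda>0$ of the horizon. Assume that every curve in $B$ of finite $h$-length, along which $f$ is bounded away from zero, has an endpoint in $B$. Then $M_+$ is equivalent to a finite quotient of the exterior of the CCLP black hole or of its near-horizon geometry. In particular, $B$ is diffeomorphic to $\R\times\Sigma$.
\end{cor}

\begin{proof}
Equation \eqref{eq:Q} is an analytic elliptic equation for local potentials, so $h$ is real-analytic \cite{Mor}. Let $B_\eps$ be the region $\rho>0$, $1+\eps\rho>0$, $R<0$ of \eqref{eq:Calabi}. Theorem \ref{thm:main} provides a local isometry into $B$, defined for small $\rho$. It preserves $f=-24/R$, so by our hypothesis it can be continued along every compact path in $B_\eps$ (compare \cite[Chapter VI, \S6]{KN}).

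Suppose that $\eps<0$, and follow a radial path with $\eta=0$, where $K>0$. By \eqref{eq:eigen}, $R$ tends to zero as $\rho\to(1-K)/(3|\eps|)<1/|\eps|$. The image of the path has finite length, and $f\to\infty$ along it. It can have no endpoint, which is a contradiction.

Hence $\eps\ge0$, and $B_\eps=(0,\infty)\times S^3$ is simply connected. We obtain a local isometry $\pi:B_\eps\to B$. It also preserves the metric $(1+|R|)h$, which is complete on $B_\eps$, and so $\pi$ is a covering. Its fibres are finite because the level sets of $R$ are compact. The deck group preserves the distance from the apex and the radial geodesics, whence $B\cong\R\times\Sigma$.

Finally, $d(\pi^*\omega-\omega_\eps)$ is the real part of a holomorphic $2$-form that vanishes for small $\rho$. Thus $\pi^*\omega-\omega_\eps$ is exact, and by Theorem \ref{thm:GG} the map $\pi$ lifts to the required covering of $M_+$.
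\end{proof}

\section{Resonant horizons}

In this section $a=b$, and we prove Theorem \ref{thm:counter}. All tensors will be $\xi$-invariant, so that $q=0$ and $j$ is an integer. We write $P(n,j)$ for \eqref{eq:P0} with $\nu=n$ and $\mu=\kappa j(j+1)$. It factors as
\begin{equation}\label{eq:factor}
P=p\,\big(p+4y(x-1)\big),\qquad p=(x-3y)(x+y)+2\kappa x+2y .
\end{equation}
We first find resonances that produce no further resonance at higher orders.

\begin{lem}\label{lem:res}
For a dense set of $\kappa\in(0,1)$ there are integers $n\ge4$ and $j\ge1$ such that $P(n,j)=0$, $x>0$ and
\[
P(ln+i,j')\ge\tfrac1{16}(l+i)^8
\]
for all integers $l\ge1$, $i\ge0$ and $0\le j'\le lj$ with $(l,i)\ne(1,0)$.
\end{lem}

\begin{proof}
Fix an interval $[\kappa_1,\kappa_2]\subset(0,1)$, and take $n,j$ large with $n^2/j^2$ close to its midpoint. Then $x=n^2-\kappa j(j+1)$ is greater than $3y$ at $\kappa_1$ and smaller than $2y$ at $\kappa_2$. We have $p>0$ where $x=3y$, and $p<0$ where $x=2y$. So at some $\kappa$ in the interval, $p=0$ and $2y<x<3y$.

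Let $x',y'$ be the quantities belonging to $(ln+i,j')$, and put $\sigma=y/n$. Then $\sigma\le\sqrt{(1+2\kappa_2)/3}<1$, and
\[
x'\ge l^2x+2lni+i^2\ge(l+i)^2,\qquad y'=ly+\sigma i .
\]
If $l\ge2$, it follows that $x'\ge4y'$. The same holds for $l=1$ and $i\ge1$, provided that $n\ge\sigma(n+2)$, which is true for large $n$. Both factors in \eqref{eq:factor} are then at least $x'^2/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Take $\kappa,n,j$ as in Lemma \ref{lem:res}. Since $a\mapsto\kappa$ is a homeomorphism of $(0,1)$, the corresponding values of $a$ are dense. Let $Y$ be a non-zero real $T^2$-invariant function of spin $j$.

The substitution $\varrho=\rho/(1+\eps\rho)$ identifies the base \eqref{eq:Calabi} holomorphically with a domain in the cone, whose radial function we now call $\varrho$. With a suitable sign for $\theta$, its K\"ahler form is $\Omega_\eps=d\big(\varrho(1-\eps\varrho)^{-1}\theta\big)$.

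\medskip\noindent\textbf{Step 1: the K\"ahler metric.}
Let $\|\cdot\|_A$ be the norm of the Fourier algebra of $\mathrm{SU}(2)$ \cite{Eym}. It is submultiplicative, dominates the uniform norm, and is additive over the decomposition into spins. On functions of spin at most $j'$, a left-invariant vector field has norm $O(j')$.

Let $\mathcal A_r$ be the Banach algebra of double series
\[
u=\sum_{l,i\ge0}\varrho^{ln+i}u_{l,i},\qquad\|u\|_r=\sum_{l,i}(1+l+i)^r\|u_{l,i}\|_A<\infty,
\]
where $u_{l,i}$ has spin at most $lj$. We regard the indices $l$ and $i$ as independent. The field $\varrho\partial_\varrho$ and the left-invariant fields map $\mathcal A_r$ boundedly to $\mathcal A_{r-1}$. The expression
\[
\mathcal N(\eps,u)=\varrho^3\mathcal Q\big(\Omega_\eps+\sqrt{-1}\,\partial\bar\partial(\varrho u)\big)
\]
is a rational function of $\eps\varrho$ and of the derivatives of $u$ of order at most eight along these fields. It has constant coefficients and is regular at the origin. Hence $\mathcal N$ is analytic from a neighbourhood of zero in $\R\times\mathcal A_8$ to $\mathcal A_0$.

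Let $\mathcal X_r\subset\mathcal A_r$ consist of the real $T^2$-invariant series with $u_{0,i}=0$ and $u_{1,i}\in\R Y$ for all $i$. Let $\mathcal X'_r$ be the subspace in which also $u_{1,0}=0$. We claim that $\mathcal N(\eps,u)\in\mathcal X_0'$ for $u\in\mathcal X_8$. The terms with $l=0$ vanish because $h_\eps$ solves \eqref{eq:Q}. Those with $l=1$ are obtained from the $u_{1,i}$ by $\mathrm U(2)$-invariant linear operators, and so lie in $\R Y$. The term $(1,0)$ vanishes because $P(n,j)=0$.

By Lemma \ref{lem:P}, the derivative of $\mathcal N$ in $u$ at the origin multiplies the part of $u_{l,i}$ of spin $j'$ by $-P(ln+i,j')/16$. By Lemma \ref{lem:res}, it is an isomorphism $\mathcal X'_8\to\mathcal X'_0$. For small $\eps>0$ and $s\ne0$, the implicit function theorem yields a solution
\[
u=s\varrho^nY+O(\varrho^{n+1})
\]
of $\mathcal N(\eps,u)=0$. In view of the bound on the spins, $u$ is analytic in $(\varrho,x)$ for small $|\varrho|$. Let $h$ be the resulting toric K\"ahler metric. It has $R<0$ for small $\varrho>0$.

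\medskip\noindent\textbf{Step 2: the form $\omega$.}
Expand $\Theta-\Theta_\eps=\sum_{d\ge n-1}\Theta_d$, where $\Theta_d$ has weight $d$ under $\varrho\partial_\varrho$. By Theorem \ref{thm:GG}, each $(2,1)$-form $\partial\Theta_d$ is closed. Let $X$ be the $(0,1)$-part of $\varrho\partial_\varrho$. By $\xi$-invariance, $\mathcal L_X\partial\Theta_d=\frac d2\partial\Theta_d$. So the $(2,0)$-form $\varsigma_d=-\frac2d\,\iota_X\partial\Theta_d$ has exterior derivative $-\partial\Theta_d$, and $\Theta_d+\varsigma_d+\bar\varsigma_d$ is closed. Therefore
\[
\omega=\omega_\eps+\sum_{d\ge n-1}\frac1d\,\iota_{\varrho\partial_\varrho}(\Theta_d+\varsigma_d+\bar\varsigma_d)
\]
converges for small $\varrho$ and satisfies \eqref{eq:Theta}. By Theorem \ref{thm:GG}, we obtain a toric supersymmetric solution $(g,F)$ for small $\varrho>0$.

\medskip\noindent\textbf{Step 3: the horizon.}
We use the Gaussian null coordinates of $g_\eps$ and the frame $e_0,\dots,e_4$ of Section 5. By $\mathrm U(2)$-symmetry and \eqref{eq:fF}, $\varrho$ is an analytic function of $\lambda$ with a simple zero at $\lambda=0$, and the projection to the space $S^2$ of Reeb orbits is the Hopf map. The forms $d\varrho/\varrho$ and $\theta=\pm J\,d\varrho/\varrho$ have analytic components up to $\lambda=0$.

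The tensors constructed above are $\xi$-invariant, so they are built from these two forms and from tensors on $S^2$. It follows that the frame components of $g-g_\eps$ and $F-F_\eps$ are analytic and $O(\lambda^n)$. In coordinates they are analytic and $O(\lambda^{n-2})$.

Since $n\ge4$, the pair $(g,F)$ extends analytically across $\lambda=0$, and this hypersurface is a horizon with parameters $(a,a)$. The field equations hold across it by analyticity. The Killing spinor extends too, being parallel for an analytic connection on a simply connected neighbourhood.

\medskip\noindent\textbf{Step 4: the solution is new.}
By \eqref{eq:eigen}, the base of every CCLP black hole and near-horizon geometry has a constant Ricci eigenvalue. This property is preserved by equivalences. One Ricci eigenvalue of $h$ is $(\kappa-1)\varrho^{-1}+O(1)$. By the proof of Lemma \ref{lem:P}, the other is
\[
-\tfrac32\eps-\tfrac14\,s\,n^2(x+3n+2)\,\varrho^{n-1}Y+O(\varrho^n).
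\]
Both are analytic and non-constant, so neither is constant on an open set.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} S.~Agmon, L.~Nirenberg, Properties of solutions of ordinary differential equations in Banach space, \emph{Comm. Pure Appl. Math.} 16 (1963), 121--239.
\bibitem{Ale} S.~Alexakis, Unique continuation for the vacuum Einstein equations, arXiv:0902.1131.
\bibitem{CM} D.~Cassani, D.~Martelli, Comments on supersymmetric solutions of minimal gauged supergravity in five dimensions, \emph{Class. Quantum Grav.} 33 (2016), 115013.
\bibitem{CCLP} Z.-W.~Chong, M.~Cveti\v c, H.~L\"u, C.~N.~Pope, General nonextremal rotating black holes in minimal five-dimensional gauged supergravity, \emph{Phys. Rev. Lett.} 95 (2005), 161301.
\bibitem{Eym} P.~Eymard, L'alg\`ebre de Fourier d'un groupe localement compact, \emph{Bull. Soc. Math. France} 92 (1964), 181--236.
\bibitem{GG} J.~P.~Gauntlett, J.~B.~Gutowski, All supersymmetric solutions of minimal gauged supergravity in five dimensions, \emph{Phys. Rev. D} 68 (2003), 105009.
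\bibitem{GK} I.~C.~Gohberg, M.~G.~Krein, \emph{Introduction to the Theory of Linear Nonselfadjoint Operators}, Amer. Math. Soc., 1969.
\bibitem{GGPS} J.~Grover, J.~B.~Gutowski, G.~Papadopoulos, W.~A.~Sabra, Index theory and supersymmetry of 5D horizons, arXiv:1303.0853.
\bibitem{GGS} J.~Grover, J.~B.~Gutowski, W.~A.~Sabra, Supersymmetric AdS black rings, arXiv:1306.0017.
\bibitem{GR} J.~B.~Gutowski, H.~S.~Reall, Supersymmetric AdS$_5$ black holes, \emph{JHEP} 02 (2004), 006.
\bibitem{HKS} G.~T.~Horowitz, M.~Kolanowski, J.~E.~Santos, Almost all extremal black holes in AdS are singular, \emph{JHEP} 01 (2023), 162.
\bibitem{Kat} D.~Katona, Uniqueness of extremal charged black holes in de Sitter, arXiv:2403.08467.
\bibitem{KL} D.~Katona, J.~Lucietti, Uniqueness of the extremal Schwarzschild de Sitter spacetime, arXiv:2309.04238.
\bibitem{KN} S.~Kobayashi, K.~Nomizu, \emph{Foundations of Differential Geometry I}, Interscience, 1963.
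\bibitem{Kot} B.~Kotschwar, Backwards uniqueness for the Ricci flow, \emph{Int. Math. Res. Not.} (2010), 4064--4097.
\bibitem{KLR} H.~K.~Kunduri, J.~Lucietti, H.~S.~Reall, Do supersymmetric anti-de Sitter black rings exist?, \emph{JHEP} 02 (2007), 026.
\bibitem{LL} C.~Li, J.~Lucietti, Transverse deformations of extreme horizons, arXiv:1509.03469.
\bibitem{LNO1} J.~Lucietti, P.~Ntokos, S.~G.~Ovchinnikov, On the uniqueness of supersymmetric AdS$_5$ black holes with toric symmetry, arXiv:2208.00896.
\bibitem{LNO2} J.~Lucietti, P.~Ntokos, S.~G.~Ovchinnikov, All separable supersymmetric AdS$_5$ black holes, arXiv:2311.06124.
\bibitem{LO} J.~Lucietti, S.~G.~Ovchinnikov, Uniqueness of supersymmetric AdS$_5$ black holes with $\mathrm{SU}(2)$ symmetry, arXiv:2105.08542.
\bibitem{Mor} C.~B.~Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I, \emph{Amer. J. Math.} 80 (1958), 198--218.
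\bibitem{Zhou} Y.~Zhou, Finite determination of Einstein metrics near degenerate Killing horizons, arXiv:2611.11495.
\bibitem{CKY} \emph{Uniqueness of toric supersymmetric AdS$_5$ black holes with hidden symmetry}, arXiv:2612.21238.
\end{thebibliography}

\end{document}
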